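\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\bl}{{\bar\lambda}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
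\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title[Non-gradient stationary states in Lipschitz domains]{Poincar\'e inequality, universal current noise, and Gaussian fluctuations for stationary non-equilibrium states of non-gradient lattice gases in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study attractive lattice gases with at most $K$ particles per site, among them the non-gradient generalized exclusion process, in contact with reservoirs along the boundary of a bounded Lipschitz domain in dimension $d\ge3$. For arbitrary reservoir chemical potentials we prove: the hydrostatic limit and Fick's law; the predicted formula for the variance of the stationary current, and hence that the Fano factor does not depend on the shape of the domain; and fluctuating hydrodynamics for the stationary dynamics. If the chemical potentials lie in a short enough interval, of length independent of the size of the system, we prove that the stationary state satisfies a Poincar\'e inequality uniformly in the domain, relaxes in diffusive time, and has Gaussian density fluctuations with the long-range covariance predicted by Spohn. No duality and no gradient condition are used.
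\end{abstract}

\maketitle

\section{Introduction}
A lattice gas in contact with unequal reservoirs settles into a stationary non-equilibrium state (SNS) which carries a current. Fluctuating hydrodynamics asserts that on large scales this state depends on the microscopic dynamics only through a diffusivity and a mobility; see the survey \cite{MFT}. Two predictions have become test cases for the theory. Spohn \cite{Spohn} predicted Gaussian density fluctuations with correlations across the whole sample. Bodineau and Derrida \cite{BD04} predicted the variance of the current, and Akkermans \emph{et al.} \cite{ABDS} argued that its ratio to the mean, the Fano factor, is the same in all geometries with macroscopic contacts; see also \cite{BD26}.

In one dimension, laws of large numbers for SNS are known for gradient \cite{ELS} and non-gradient \cite{KLO95} systems. Fluctuations have been obtained for models with special structure, such as the symmetric exclusion process (SEP) \cite{DDR,LMO}, an exclusion process with energy \cite{DaCunha}, and the zero-range process, whose SNS is a product measure \cite{GNR}.

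In higher dimensions, hydrostatics of gradient exclusion processes was proved in \cite{FLM}. Our starting point is the work of Dello Schiavo, Portinale and Sau \cite{DPS}, who obtained hydrostatics and stationary fluctuations in Lipschitz domains for SEP and the symmetric inclusion process. Their proofs rest on duality, which is lost when the rates are perturbed. Without duality, the main tool for non-equilibrium fluctuations is the sharp entropy method of Jara and Menezes \cite{JM}, which works in $d\le3$. It gives the fluctuations of the SNS of a reaction--diffusion model at small coupling \cite{GJMM}. Landim and Sethuraman \cite{LS} recently treated nonlinear gradient exclusion processes on the torus, over finite times and in $d\le3$; they list higher dimensions and non-gradient systems as open.

\subsection*{Main results}
We consider nearest-neighbor attractive lattice gases with bounded occupation numbers and reversible product measures. The main example is the generalized exclusion process of Kipnis, Landim and Olla \cite{KLO94}. In every dimension $d\ge3$, in every bounded Lipschitz domain, and arbitrarily far from equilibrium,
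\begin{itemize}
\item we prove the \emph{hydrostatic limit}, \textbf{Theorem~\ref{t:hydro}};
\item we compute the mean and the \emph{variance of the stationary current}, and deduce the universality of the Fano factor, \textbf{Theorem~\ref{t:current}};
\item we show that the density fluctuations produced by the stationary dynamics follow \emph{fluctuating hydrodynamics}, \textbf{Theorem~\ref{t:dyn}}.
\end{itemize}
If the chemical potentials of the reservoirs differ by less than a constant, which does not depend on the size or shape of the system,
\begin{itemize}
\item we prove a \emph{Poincar\'e inequality} for the SNS and \emph{diffusive relaxation} to it, on every finite subset of $\Z^d$, \textbf{Theorem~\ref{t:poincare}};
\item we prove \emph{Spohn's prediction} for the fluctuations of the SNS, \textbf{Theorem~\ref{t:stat}}.
\end{itemize}
The bulk dynamics need not be close to a solvable one. We have not removed the smallness condition from the last two results. We also do not treat $d\le2$, the slow reservoirs of \cite{DPS}, or tightness in path space.

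We do not approximate the SNS to the precision of the central limit theorem. Instead we write each observable as a martingale, using the exact solution $G$ of a Kolmogorov equation, so that only a law of large numbers for the quadratic variation is needed. The response of $G$ to one extra particle plays the role of the dual random walk in \cite{DPS}. The main steps are:
\begin{itemize}
\item an \emph{energy inequality} for this response under the unknown SNS, \textbf{Proposition~\ref{p:energy}};
\item its \emph{strong convergence} to the solution of the linearized hydrodynamic equation, \textbf{Proposition~\ref{p:lin}}.
\end{itemize}
Attractiveness supplies the pointwise bounds, and $d\ge3$ supplies a Hardy inequality.

Several ingredients adapt known ideas. The bound on entropy production is as in \cite{ELS,KLO95}. Proposition~\ref{p:corr}(ii) is a version of Varadhan's theorem on closed forms \cite{Var}, and regularity of diffusivities was studied in \cite{LOV,Nag}; we prove the versions we need. Energy estimates through conditional expectations appear, in equilibrium, in \cite{GGM,FGW}. We use two-scale convergence in the spirit of \cite{All}, and we deduce the Poincar\'e inequality from a gradient estimate as in \cite{BE}. The concave weight in \S\ref{s:energy} imitates a device for elliptic systems with quadratic growth and small oscillation \cite{HW}.

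\subsection*{Organization of the paper}
The models are defined in \S\ref{s:setting} and the results are stated in \S\ref{s:results}. Auxiliary results are collected in \S\ref{s:aux}, with two proofs postponed to \S\ref{s:app}. In \S\ref{s:energy} we prove the energy and Poincar\'e inequalities. In \S\ref{s:hydro} we prove the hydrostatic limit and find the first correction to local equilibrium. The fluctuation theorems are proved in \S\ref{s:fluct}.

\section{Setting and models}\label{s:setting}
Throughout, $d\ge3$ and $K\ge1$ are integers.

\subsection*{General notation}
Configurations are elements $\eta$ of $\{0,\dots,K\}^{\Z^d}$. We write $\tau_x$ for shifts, $\delta_x$ for one particle at $x$, $\eta_B$ for the restriction to $B$, and $S_B=\sum_{x\in B}\eta_x$. On $\Z^d$ we use the maximum norm; $B_R(x)$ is the closed ball and $B_R=B_R(0)$. The unit vectors are $\mathsf e_i$. Nearest-neighbor edges are denoted by $e=\{x,y\}$ and their orientations by $b=(x,y)$, and $e_i=\{0,\mathsf e_i\}$. Formal infinite sums of local functions are used only through their increments.

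\subsection{The bulk dynamics}
A particle jumps along $b=(x,y)$ at rate $c_b=r(\eta_x,\eta_y)$, producing $\eta^b=\eta-\delta_x+\delta_y$. We assume:
\begin{itemize}
\item \emph{non-degeneracy}: $r(n,k)>0$ if $n>0$ and $k<K$, and $r(n,k)=0$ otherwise;
\item \emph{attractiveness} \cite{Coc}: $r(n,k)$ is non-decreasing in $n$ and non-increasing in $k$;
\item \emph{detailed balance}: for some positive weights $\pi$ and all $n>0$, $k<K$,
\[\pi(n)\pi(k)\,r(n,k)=\pi(n-1)\pi(k+1)\,r(k+1,n-1).\]
\end{itemize}
The generalized exclusion process has $r(n,k)=\mathbf 1\{n>0,\,k<K\}$ and $\pi\equiv1$. It is SEP for $K=1$ and is non-gradient for $K\ge2$.

Let $\pi_\la(n)\propto\pi(n)e^{\la n}$ be the probability law with chemical potential $\la$, with mean $\rho(\la)$ and variance $\chi(\la)=\rho'(\la)$. Let $\nu_\la$ be the product measure and $\sE_\la$ its expectation. The operator $\sE_{B,\la}$ integrates only the coordinates in $B$. Set $\nabla_bH=H(\eta^b)-H(\eta)$ if $c_b>0$, and $\nabla_bH=0$ otherwise. Summing over the two orientations of $e$, put
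\[L_eH=\sum_bc_b\nabla_bH,\qquad \Gamma_e(G,H)=\frac12\sum_bc_b\nabla_bG\cdot\nabla_bH,\qquad\Gamma_e(H)=\Gamma_e(H,H).\]

\subsection{Reservoirs and stationary non-equilibrium states}
Let $U\subset\Z^d$ be finite. Each $z\notin U$ is a reservoir with chemical potential $\vartheta_z$, and all the $\vartheta_z$ lie in an interval $I=[\la_-,\la_+]$ of length $\delta>0$. A function is \emph{interior} if it depends only on $\eta_U$. Let $\Pi$ integrate each $\eta_z$, $z\notin U$, against $\pi_{\vartheta_z}$. The generator is
\begin{equation}\label{e:gen}
LH=\Pi\sum_eL_eH .
\end{equation}
Here and below, except in statements about equilibrium on $\Z^d$, sums run over the edges meeting $U$. Thus, through an edge to $z\notin U$, a site with $n$ particles gains one at rate $\mathsf b_z(n)=\sum_k\pi_{\vartheta_z}(k)r(k,n)$ and loses one at rate $\mathsf d_z(n)=\sum_k\pi_{\vartheta_z}(k)r(n,k)$. These rates are reversible for $\pi_{\vartheta_z}$.

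The chain on $\{0,\dots,K\}^U$ is irreducible, and its invariant law is the SNS. We denote by $\mu$ the product of the SNS with $\bigotimes_{z\notin U}\pi_{\vartheta_z}$, and by $\E$, $\Var$ the corresponding expectation and variance. For interior $H$,
\begin{equation}\label{e:stat}
\sum_e\E L_eH=0,\qquad \cD(H):=\sum_e\E\Gamma_e(H)=-\E[HLH].
\end{equation}

For scaling limits we fix a bounded Lipschitz domain $\Omega\subset\R^d$ and $\vartheta\in C^1_b(\R^d)$, and take
\[U=\Omega_\eps=\{x\in\Z^d:\eps x\in\Omega\},\qquad\vartheta_z=\vartheta(\eps z).\]
Then $\eta(t)$ denotes the stationary process with generator $\cL=\eps^{-2}L$. Points of $\Omega$ are denoted by $q$.

\subsection{Transport coefficients}
For $a\in\R^d$ and a local function $w$, let $\ell_a=\sum_x(a\cdot x)\eta_x$ and $\Sigma w=\sum_x\tau_xw$. The mobility $\sigma$ and the diffusivity $\sD$ are given by the usual variational formula,
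\begin{equation}\label{e:sigma}
\sigma(\la)|a|^2=\inf_w\cE_\la(\ell_a+\Sigma w),\qquad \cE_\la=\sum_{i=1}^d\sE_\la\Gamma_{e_i},\qquad \sD=\frac\sigma\chi .
\end{equation}
They are scalars by cubic symmetry. They are positive and locally Lipschitz by Proposition~\ref{p:corr}. Let $\Phi'=\sigma$. The \emph{stationary profile} $\bl$ is defined by
\[\Delta\Phi(\bl)=0\ \text{ in }\Omega,\qquad \bl\in\vartheta+H^1_0(\Omega).\]
It takes values in $I$ and is $C^1$ in $\Omega$. Let $\sT_t$ be the semigroup generated by $\sD(\bl)\Delta$ with zero boundary values. It is self-adjoint on $L^2(\Omega,dq/\sD(\bl))$, with form $\int|\nabla v|^2$ on $H_0^1(\Omega)$.

\section{Main results}\label{s:results}
\subsection{Poincar\'e inequality and relaxation}
Let $\partial_xH\in\R^K$ be the vector of increments $H|_{\eta_x=n}-H|_{\eta_x=n-1}$, $1\le n\le K$. It does not depend on $\eta_x$.

\begin{theorem}[Poincar\'e inequality, \S\ref{s:energy}]\label{t:poincare}
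For every compact interval $I_0$ there are $\delta_0,C>0$, depending only on $d,K,r,I_0$, with the following property. If $I\subset I_0$ and $\delta\le\delta_0$, then for every $U$ contained in a cube of side $N$, every interior $H$, and every $t\ge0$,
\[\Var(e^{tL}H)\le Ce^{-t/(CN^2)}\sum_{x\in U}\E|\partial_xH|^2 .\]
\end{theorem}
For $t=0$ this is a Poincar\'e inequality with a constant independent of $U$. The theorem also shows that every non-zero eigenvalue of $L$ has real part at most $-1/(2CN^2)$.

\subsection{Hydrostatic limit and stationary current}
The next three theorems hold for every $\vartheta\in C_b^1(\R^d)$.

\begin{theorem}[Hydrostatic limit, \S\ref{s:hydro}]\label{t:hydro}
For every continuous function $g$ on $\overline\Omega\times\{0,\dots,K\}^{\Z^d}$,
\[\eps^d\sum_{x\in\Omega_\eps}g(\eps x,\tau_x\eta)\longrightarrow\int_\Omega\sE_{\bl(q)}g(q,\cdot)\,dq\qquad\text{in }L^1(\mu).\]
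\end{theorem}

For $\psi\in C^1_b(\R^d)$, let $Q_t(\psi)$ be the sum over $z\notin\Omega_\eps$ of $\psi(\eps z)$ times the net number of particles which entered the reservoir $z$ up to time $t$. Let $\hat\psi\in\psi+H_0^1(\Omega)$ be harmonic.

\begin{theorem}[Current noise, \S\ref{s:fluct}]\label{t:current}
We have
\[\lim_{\eps\downarrow0}\eps^d\,\frac{\E Q_t(\psi)}t=-\int_\Omega\sigma(\bl)\nabla\bl\cdot\nabla\psi,\qquad
\lim_{\eps\downarrow0}\lim_{t\to\infty}\eps^d\,\frac{\Var Q_t(\psi)}t=2\int_\Omega\sigma(\bl)|\nabla\hat\psi|^2 .\]
In particular, suppose that $\partial\Omega$ is the disjoint union of two non-empty closed sets, near which $(\vartheta,\psi)$ equals $(\la_0,0)$ and $(\la_1,1)$ respectively, with $\la_0>\la_1$. Then, whatever the shape of $\Omega$,
\begin{equation}\label{e:fano}
\lim_{\eps\downarrow0}\lim_{t\to\infty}\frac{\Var Q_t(\psi)}{\E Q_t(\psi)}=2\int_{\la_1}^{\la_0}\sigma^2\,d\la\bigg/\Big(\int_{\la_1}^{\la_0}\sigma\,d\la\Big)^2 .
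\end{equation}
\end{theorem}
This is the formula of \cite{BD04,ABDS}. For SEP it tends to $1/3$ as $\la_0\to\infty$ and $\la_1\to-\infty$.

\subsection{Stationary non-equilibrium fluctuations}
For $f\in C(\overline\Omega)$ let
\[F_f=\sum_{x\in\Omega_\eps}f(\eps x)\eta_x,\qquad Y_t(f)=\eps^{d/2}\big(F_f(\eta(t))-\E F_f\big),\qquad \tilde Y_t(f)=Y_t(f)-\E[Y_t(f)\mid\eta(0)].\]
The predicted equation, with $\dot W$ a space-time white noise, is
\begin{equation}\label{e:spde}
\partial_tY=\Delta\big(\sD(\bl)Y\big)+\nabla\cdot\big(\sqrt{2\sigma(\bl)}\,\dot W\big).
\end{equation}
We first show that $\tilde Y$ converges to its solution started from zero.

\begin{theorem}[Fluctuating hydrodynamics, \S\ref{s:fluct}]\label{t:dyn}
Let $h_j\in C_c^1([0,\infty))$ and $f_j\in C(\overline\Omega)$, for $j$ in a finite set. Then $\sum_j\int_0^\infty h_j(t)\tilde Y_t(f_j)\,dt$ converges in law to a centered Gaussian variable of variance
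\[2\int_0^\infty\!\!\int_\Omega\sigma(\bl)|\nabla\phi_s|^2\,dq\,ds,\qquad \phi_s=\sum_j\int_0^\infty h_j(s+t)\,\sT_tf_j\,dt .\]
\end{theorem}

\begin{theorem}[Stationary fluctuations, \S\ref{s:fluct}]\label{t:stat}
Suppose that $I\subset I_0$ and $\delta\le\delta_0$, as in Theorem~\ref{t:poincare}. Then the finite-dimensional distributions of $(Y_t(f))_{t\ge0,\,f\in C(\overline\Omega)}$ converge to those of the centered stationary Gaussian process with
\begin{equation}\label{e:cov}
\Cov\big(Y_t(f),Y_0(g)\big)=2\int_0^\infty\!\!\int_\Omega\sigma(\bl)\,\nabla\sT_{t+s}f\cdot\nabla\sT_sg\,dq\,ds,\qquad t\ge0.
\end{equation}
\end{theorem}

\begin{remark}[Long-range correlations]
Differentiating $\int\chi(\bl)\,\sT_sf\,\sT_sg$ in $s$ shows that \eqref{e:cov} at $t=0$ equals
\[\int_\Omega\chi(\bl)fg-\int_0^\infty\!\!\int_\Omega\nabla\sigma(\bl)\cdot\nabla(\sT_sf\,\sT_sg)\,dq\,ds .\]
The first term is local equilibrium. The second is Spohn's long-range correlation, whose source is $\Delta\sigma(\bl)$.
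\end{remark}

\section{Auxiliary results}\label{s:aux}
In \S\S\ref{s:aux}, \ref{s:energy} and \ref{s:app} the set $U$ is arbitrary, and constants depend on $d,K,r$ and a compact interval $I_0\supset I$. Constants in local estimates may also depend on the size of the cube involved.

\subsection{Monotonicity and local calculus}
Let $u_xH$ be the first entry of $\partial_xH$. Let $\Lip(H)$ be the supremum, over $x$ and $\eta$, of the absolute values of all the entries. Define
\[V=\log\frac{\mu(\eta_U)}{\nu_0(\eta_U)}+\sum_{z\notin U}\vartheta_z\eta_z .\]

\begin{lemma}\label{l:mono}
\emph{(i)} $\Lip(e^{tL}H)\le\Lip(H)$ for interior $H$. \emph{(ii)} All entries of $\partial_xV$ lie in $I$.
\end{lemma}
\begin{proof}
Couple two copies so that they perform each transition together at the smaller of the two rates. By attractiveness, and since $\mathsf b_z$ is non-increasing and $\mathsf d_z$ non-decreasing, this coupling preserves the order and never increases the difference of the particle numbers. This proves (i).

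Let $\la=\la_-$. The adjoint of $L$ in $L^2(\nu_\la)$ is a Markov generator plus a potential. The generator has the same bulk part, birth rates $e^{\la-\vartheta_z}\mathsf b_z$ and death rates $e^{\vartheta_z-\la}\mathsf d_z$, so it is attractive. The potential is the sum over boundary edges $\{x,z\}$ of
\[(e^{\la-\vartheta_z}-1)\,\mathsf b_z(\eta_x)+(e^{\vartheta_z-\la}-1)\,\mathsf d_z(\eta_x),\]
which is non-decreasing in $\eta$. By the Feynman--Kac formula, the density of $\nu_\la e^{tL}$ with respect to $\nu_\la$ is non-decreasing. Letting $t\to\infty$ gives the lower bound in (ii). For $\la=\la_+$ the potential is non-increasing, which gives the upper bound.
\end{proof}

By (ii), changing a bounded number of coordinates changes $\mu$ by a bounded factor. We use this \emph{finite-energy property} freely.

For finite $B$, let $J_B$ act on $\eta_B$, with the other coordinates frozen, as the Euclidean projection onto the orthogonal complement of the \emph{affine} functions $a+uS_B$. Set
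\[|H|_B=\max_{\eta_B}\max_{x\in B}|\partial_xH|,\qquad [H]_B=\max_{\eta_B}|J_BH|,\qquad s_B=[V]_B\le C\delta .\]
These are functions of $\eta_{B^c}$, and we drop the index $B$ when it is clear. Let $B$ be an edge or a cube with at least two sites, and let $y\in B$. By equivalence of norms,
\begin{equation}\label{e:norms}
[H]_B^2\asymp\max_{\eta_B}\Big(\sum_{e\subset B}\Gamma_e(H)+\sum_{x\ne z\in B}|\partial_z\partial_xH|^2\Big),\qquad c[H]_B\le|H|_B\le|\partial_yH|+C[H]_B ,
\end{equation}
where all edges of $B$ are included. Given $\eta_{B^c}$, we have $V=a+\la S_B+O(s_B)$ for some $\la\in I$, and hence
\begin{equation}\label{e:freeze}
\mu(\eta_B\mid\eta_{B^c})=\nu_\la(\eta_B)\big(1+O(s_B)\big).
\end{equation}
To \emph{freeze $B^c$} means to condition on $\eta_{B^c}$, with $\la$ denoting this $\eta_{B^c}$-measurable value. By detailed balance,
\begin{equation}\label{e:ibp}
\E[L_eH\mid\eta_{e^c}]=-\E[\tilde\Gamma_e(V,H)\mid\eta_{e^c}],\qquad\tilde\Gamma_e(V,H):=\frac12\sum_bc_b(e^{\nabla_bV}-1)\nabla_bH .
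\end{equation}

\subsection{Hardy inequality}
Write $\Gamma^\La=\sum_{e\cap\La=\emptyset}\Gamma_e$, $\Gamma^x=\Gamma^{\{x\}}$, and
\[\cD^x(w)=\E\Gamma^x(w),\qquad\cF(H)=\sum_x\cD^x(\partial_xH),\qquad\cQ(H)=\cD(H)+\cF(H).\]

\begin{lemma}\label{l:hardy}
Let $w$ be an interior vector-valued function, $x\in\Z^d$, $R\ge1$ and $R'=R^{2d}$. With $C$ independent of $R$,
\begin{align}
R^{-d}\sum_{0<|z-x|\le R}\E|\partial_zw|^2&\le CR^{-1/2}\,\cD^x(w),\label{e:trans}\\
\sum_{0<|z-x|\le R}\frac{\E|\partial_zw|^2}{|z-x|^2}&\le C\cD^x(w)+C\sum_{e\subset B_{R'}(x)}\E\big[s_e^2|w|_e^2\big].\label{e:hardy}
\end{align}
\end{lemma}
\begin{proof}
Inequality \eqref{e:trans} is proved in \S\ref{s:moving}. Let $a(z)=(\E|\partial_zw|^2)^{1/2}$. For $e=\{z,z'\}$, let $\varsigma$ exchange $\eta_z$ and $\eta_{z'}$. Then $\partial_z(w\circ\varsigma)=(\partial_{z'}w)\circ\varsigma$. The difference $w\circ\varsigma-w$ is a sum of at most $K$ increments along $e$, and $\varsigma$ changes $\mu$ by a factor $1+O(s_e)$. Hence
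\[|a(z)-a(z')|^2\le C\,\E\big[\Gamma_e(w)+s_e^2|w|_e^2\big].\]
On $B_{R'}(x)\setminus\{x\}$ the classical Hardy--Poincar\'e inequality reads
\[\sum_z|z-x|^{-2}|a(z)-\bar a|^2\le C\sum_{z\sim z'}|a(z)-a(z')|^2,\]
where $\bar a$ is the average of $a$. By \eqref{e:trans} at radius $R'$ we have $R^d\bar a^2\le C\cD^x(w)$, and \eqref{e:hardy} follows.
\end{proof}
By \eqref{e:norms} and \eqref{e:trans}, every interior $H$ satisfies
\begin{equation}\label{e:Q}
\sum_x\E[H]^2_{B_R(x)}\le C_R\,\cQ(H).
\end{equation}

\subsection{Functions of the conditional laws}
For a cube $\La$ meeting $U$, let $p_\La$ be the conditional law of $\eta_{\La\cap U}$ given all other coordinates, and let $p_x=p_{\{x\}}$. This is an interior function which does not depend on $\eta_\La$. By Lemma~\ref{l:mono} it stays in a compact convex set of strictly positive laws, and
\begin{equation}\label{e:p}
\Gamma^\La(p_\La)\asymp\max_{\eta_\La}\sum_{x\in\La}\Gamma^\La(\partial_xV).
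\end{equation}

\begin{lemma}\label{l:ito}
Let $h$ be an interior vector-valued function not depending on $\eta_\La$. Let $\Theta(p,h)$ be smooth in $p$, with $p$-derivative $\Theta'$. Write $p=p_\La$, write $p^b,h^b$ for the values at $\eta^b$, and set
\[\hat\Theta=\Theta(p,h)+\Theta'(p,h)\cdot(\mathbf 1_{\eta_{\La\cap U}}-p),\qquad
\mathsf r_b=\Theta(p,h^b)-\Theta(p^b,h^b)-\Theta'(p^b,h^b)\cdot(p-p^b).\]
Then
\[\sum_{b\cap\La=\emptyset}\E\big[c_b\big(\Theta(p,h^b)-\Theta(p,h)-\mathsf r_b\big)\big]=-\sum_{e\cap\La\ne\emptyset}\E L_e\hat\Theta .\]
\end{lemma}
\begin{proof}
The point mass $\mathbf 1_{\eta_{\La\cap U}}$ has conditional mean $p$. So the summand on the left equals $\E[c_b\nabla_b\hat\Theta]$, and the claim is \eqref{e:stat} for $\hat\Theta$.
\end{proof}

\subsection{Correctors}\label{s:corr}
A \emph{potential} at $\la$ is a family $\Psi=(\Psi_B)$ in $L^2(\nu_\la)$, indexed by finite sets, such that $J_B\Psi_{B'}=\Psi_B$ for $B\subset B'$ and $\Psi_{x+B}=\tau_x\Psi_B$. Any linear operation on the coordinates in $B$ which annihilates affine functions can be applied to $\Psi$, by applying it to $\Psi_B$. We also require
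\begin{equation}\label{e:potnorm}
\|\Psi\|^2:=\cE_\la(\Psi)+\sE_\la\Gamma^0(\partial_0\Psi)+\sum_{z\ne0}|z|^{-2}\sE_\la|\partial_z\partial_0\Psi|^2<\infty .
\end{equation}
By \eqref{e:norms}, potentials form a Hilbert space. It contains each $\ell_a+\Sigma w$. Since $\nu_\la$ is exchangeable, the proof of \eqref{e:hardy} gives:
\begin{equation}\label{e:eqhardy}
\text{if }\liminf_{R\to\infty}R^{-d}\!\!\sum_{0<|z|\le R}\!\!\sE_\la|\partial_z\partial_0\Psi|^2=0,\text{ the third term in \eqref{e:potnorm} is at most $C$ times the second.}
\end{equation}
The \emph{slope} of $\Psi$ is the vector with components $\sE_\la(u_{\mathsf e_i}-u_0)\Psi$. The slope of $\ell_a+\Sigma w$ is $a$.

For a positive law $p$ on $\{0,\dots,K\}$ with mean $m_p$ and variance $v_p$, define
\[\xi_p=\frac{\eta-m_p}{v_p},\qquad \sR_pG=E_p[\xi_pG],\qquad\sA_pG=\sR_pG+\xi_p\big(G-E_pG-(\eta-m_p)\sR_pG\big).\]
Thus $\sR_pG$ is the regression slope of $G$ on the occupation number. Differentiating in $p$ shows that $\sA_pG$ is the function $\hat\Theta$ of Lemma~\ref{l:ito} for $\Theta=\sR_pG$. For $p=\pi_\la$ we drop the index. With $\bar\eta=\eta-\rho(\la)$, the adjoint in $L^2(\pi_\la)$ is
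\begin{equation}\label{e:adj}
\sA^*v=\xi v-\sE_\la[\xi v]-\xi\,\sE_\la[v(\bar\eta^2-\chi)]/\chi .
\end{equation}
Let $\sA_x$ act at the site $x$, and let $\sA_e=\sA_x+\sA_y$ for $e=\{x,y\}$. Both $\sA_e$ and $\sA_e^*$ map $1$ and $S_e$ to functions of $S_e$. Therefore
\[\cB_e(v,G):=\Gamma_e(v,\sA_eG)-\Gamma_e(\sA_e^*v,G)\]
depends only on $J_ev$ and $J_eG$.

Let $\Psi^n_{\la,a}=\ell_a+\Sigma w^n_{\la,a}$ minimize \eqref{e:sigma} over the functions $w$ of $\eta_{B_n}$. The null space of this finite-dimensional problem does not depend on $\la$. So we may choose $w^n_{\la,a}$ linear in $a$ and smooth in $\la$.

\begin{proposition}[Correctors, \S\ref{s:corrproof}]\label{p:corr}\leavevmode
\begin{enumerate}
\item[(i)] $\|\Psi^n_{\la,a}\|\le C|a|$ for $\la\in I_0$, and $\Psi^n_{\la,a}$ converges in norm to a potential $\Psi_{\la,a}$. It satisfies $\cE_\la(\Psi_{\la,a},\ell_{a'}+\Sigma w)=\sigma(\la)\,a\cdot a'$ for all $a'$ and all local $w$.
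\item[(ii)] If a potential $\Psi$ has slope $a$ and $\cE_\la(\Psi,\Sigma w)=0$ for all local $w$, then $\Psi=\Psi_{\la,a}$.
\item[(iii)] $\sD$ is positive and locally Lipschitz, and $\sum_i\sE_\la\cB_{e_i}(\Psi_{\la,a},\Psi_{\la,a'})=-\sD'(\la)\,a\cdot a'$ for a.e.\ $\la$.
\end{enumerate}
\end{proposition}

\section{Proof of Theorem~\ref{t:poincare}}\label{s:energy}
Fix a large integer $m$. In this section $\La$ ranges over the cubes of side $1,2,4,\dots,2^m$, with weights
\[\omega_\La=m^{-1/2}\ \text{ if }|\La|=1,\qquad\omega_\La=(m|\La|)^{-1}\ \text{ otherwise}.\]
Until $m$ is chosen, $c,C$ do not depend on $m$, while $c_m,C_m$ and $O(\cdot)$ may.

\subsection{A coercivity estimate in equilibrium}
For $e=\{x,y\}$ let $B=B_{2^{m+2}}(x)$, and set
\[\cM_e=\sum_{\La\cap e\ne\emptyset}\omega_\La(1-\sE_{\La,\la}),\qquad\sH_x(H)=\sum_{0<|z-x|\le2^{m+1}}\frac{|\partial_z\partial_xH|^2}{|z-x|^2}.\]

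\begin{lemma}\label{l:garding}
For large $m$, all $\la\in I_0$ and all $H$,
\[\sE_{B,\la}\Gamma_e(\cM_eH,H)\ge\sE_{B,\la}\Big[\frac12\Gamma_e(H)-\frac Cm\big(\sH_x(H)+\sH_y(H)\big)\Big].\]
\end{lemma}
\begin{proof}
Norms are taken in $L^2(\sE_{B,\la})$. Let $b=(x,y)$ and fix a side $l$. There are $l^d+l^{d-1}$ cubes of side $l$ meeting $e$. If $e\subset\La$, then $\nabla_b\sE_{\La,\la}H=0$. For the $l^{d-1}$ cubes containing only $x$, this increment is an entry of $\sE_{\La,\la}\partial_yH$. For the $l^{d-1}$ cubes containing only $y$, it is minus an entry of $\sE_{\La,\la}\partial_xH$. By the Efron--Stein inequality and \eqref{e:norms}, each of these entries is within distance $CX_l$ of $\sE_{B_l(x),\la}u_xH$, where
\[X_l^2=\sE_{B,\la}\Big[\Gamma_e(H)+\sum_{x'\in e}\ \sum_{0<|z-x'|\le2l}|\partial_z\partial_{x'}H|^2\Big].\]
The common value cancels between the two families of cubes. Hence
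\[\Big\|\nabla_b\Big(l^{-d}\sum_{\La\cap e\ne\emptyset,\ |\La|=l^d}(1-\sE_{\La,\la})H-H\Big)\Big\|\le C\frac{X_l}l ,\]
and the same holds for the opposite orientation. Summing over dyadic $l$ gives $\sum_lX_l^2/l^2\le C\sE_{B,\la}[\Gamma_e(H)+\sH_x(H)+\sH_y(H)]$. By the Cauchy--Schwarz inequality in $l$,
\[\sE_{B,\la}\Gamma_e(\cM_eH-H)\le\frac Cm\,\sE_{B,\la}\big[\Gamma_e(H)+\sH_x(H)+\sH_y(H)\big].\]
Conclude with $\Gamma_e(\cM_eH,H)\ge\frac34\Gamma_e(H)-\Gamma_e(\cM_eH-H)$.
\end{proof}

\subsection{The energy inequality}
For a law $p$ of $\eta_{\La\cap U}$, let $\la(p)$ be the parameter for which $\nu_{\la(p)}$ and $p$ give the same mean to $S_{\La\cap U}$. By Lemma~\ref{l:mono} and Harris' inequality, $\la(p_\La)\in I$. Let $A$ be either $0$ or $1/\delta$, and define
\begin{gather*}
\kappa(p)=1-\frac A{|\La|}\Ent(p\mid\nu_{\la_-}),\qquad\Theta_0(p;H,G)=\frac{\Cov_{\La\cap U,\la(p)}(H,G)}{\chi(\la(p))},\qquad\Theta=\kappa\,\Theta_0,\\
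\cW(H,G)=\sum_{\La\cap U\neq\emptyset}\omega_\La\,\E\,\Theta(p_\La;H,G).
\end{gather*}
Here $\Ent$ is relative entropy and the covariance is taken under $\sE_{\La\cap U,\la(p)}$. The entropy of $p_\La$ is $O(\delta^2)$. When $A=1/\delta$ we assume $\delta$ so small that $\kappa\ge1/2$. In both cases, for interior $H$,
\begin{equation}\label{e:Wequiv}
c_m\sum_x\E|\partial_xH|^2\le\cW(H,H)\le C_m\sum_x\E|\partial_xH|^2 .
\end{equation}
With a sufficiently large radius $R=R(m)$, set
\[\cG(H)=\sum_\La\E\big[|H|_\La^2\,\Gamma^\La(p_\La)\big],\qquad\cK(H)=\cG(H)+\sum_x\E\big[s^2_{B_R(x)}|H|^2_{B_R(x)}\big].\]

\begin{proposition}[Energy inequality]\label{p:energy}
One can choose $m$ and $c,C,\delta_0>0$ so that, for all interior $H$:
\begin{enumerate}
\item[(i)] if $A=0$, then $\cW(H,-LH)\ge c\cQ(H)-C\cK(H)$;
\item[(ii)] if $A=1/\delta$ and $\delta\le\delta_0$, then $\cW(H,-LH)\ge c\cQ(H)$.
\end{enumerate}
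\end{proposition}
\begin{proof}
Apply Lemma~\ref{l:ito}, with $h$ the vector of values of $H$ as $\eta_{\La\cap U}$ varies. Since $\Theta$ is quadratic in $h$,
\begin{equation}\label{e:ident}
2\E\Theta(p;H,-LH)=\sum_{b\cap\La=\emptyset}\E\big[c_b\big(\Theta(p;\nabla_bH,\nabla_bH)-\mathsf r_b\big)\big]+\sum_{e\cap\La\ne\emptyset}\E\big[2\Theta(p;H,-L_eH)+L_e\hat\Theta\big].
\end{equation}
We multiply by $\omega_\La$, sum, and estimate the two parts. We use the weighted energies
\[\cD_H=\sum_x\sum_{e\ni x}\E\big[|\partial_xH|^2\Gamma_e(V)\big],\qquad\cF_H=\sum_x\E\big[|\partial_xH|^2\Gamma^x(\partial_xV)\big].\]

\emph{Step 1: edges away from the cube.} On the segment from $p$ to $p^b$ we have $|\kappa'|\le C_mA\delta\le C_m$ and $\kappa''\le-A/|\La|$. The form $\Theta_0(p;H,H)$ is comparable to $|H|^2_\La$, and its first two $p$-derivatives are $O(|H|_\La^2)$. Hence
\[-\mathsf r_b\ge(c_\La A-C_\La)\,|p-p^b|^2\,|H|^2_\La(\eta^b),\]
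with constants depending only on the side of $\La$. The terms $\Theta(p;\nabla_bH,\nabla_bH)$ are non-negative, and we keep them only for $|\La|=1$. By the change of variables $\eta\mapsto\eta^b$ and by \eqref{e:p}, the first part of \eqref{e:ident} contributes at least
\begin{equation}\label{e:far}
cm^{-1/2}\big(\cF(H)+A\cF_H\big)+(c_mA-C_m)\,\cG(H).
\end{equation}

\emph{Step 2: edges meeting the cube.} Fix $e$, take $B$ as in Lemma~\ref{l:garding}, and freeze $B^c$. Write $H=a+uS_B+O([H])$. For every $\La$ meeting $e$ we have $\la(p_\La)=\la+O(s)$. Also $L_eH=O([H])$.

Suppose first that $B\subset U$. Then $\kappa(p_\La)=\kappa_\la+O(s)$, where $\kappa_\la=1-A\Ent(\pi_\la\mid\pi_{\la_-})$. By \eqref{e:freeze} and reversibility,
\begin{equation}\label{e:near1}
\sum_{\La\cap e\ne\emptyset}\omega_\La\E\big[\Theta(p_\La;H,-L_eH)\mid\eta_{B^c}\big]=\frac{\kappa_\la}{\chi(\la)}\sE_{B,\la}\Gamma_e(\cM_eH,H)+O\big(s|H|[H]+A\delta^2[H]^2\big).
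\end{equation}
Next, $\Theta_0(p;uS_B,uS_B)=|\La|u^2$ does not depend on $p$. Therefore
\[\hat\Theta=|\La|u^2-Au^2\log\frac{p_\La}{\nu_{\la_-}}(\eta_\La)+O(|H|[H]).\]
Moreover $\log(p_\La/\nu_{\la_-})=(1-\sE_{\La,\la})V-\la_-S_\La+O(s^2)$, up to a function of $\eta_{B^c}$. The sum $\sum_{\La\cap e\neq\emptyset}\omega_\La S_\La$ is unchanged by jumps along $e$. Since $As=O(1)$, formulas \eqref{e:ibp} and \eqref{e:freeze} give
\begin{equation}\label{e:near2}
\sum_{\La\cap e\ne\emptyset}\omega_\La\E\big[L_e\hat\Theta\mid\eta_{B^c}\big]=Au^2\,\sE_{B,\la}\Gamma_e(\cM_eV,V)+O\big(s|H|[H]+s^2|H|^2\big).
\end{equation}

If $B\not\subset U$, then $|H|=O([H])$ by \eqref{e:norms}, because $\partial_zH=0$ for $z\notin U$. In this case $\kappa(p_\La)=\kappa_\la+O(A\delta^2)$, so \eqref{e:near1} still holds; note that $\sE_{\La\cap U,\la}H=\sE_{\La,\la}H$. Both sides of \eqref{e:near2} are $O(s[H]^2)$, so it holds as well.

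Now apply Lemma~\ref{l:garding} to $H$ and to $V$. Return to $\mu$ by \eqref{e:freeze}, and use $|\partial_xH|^2=Ku^2+O(|H|[H])$ for $x\in e$. The new errors are of the same types. Thus the second part of \eqref{e:ident} contributes at least
\begin{multline}\label{e:near}
c\big(\cD(H)+A\cD_H\big)-\frac Cm\sum_x\E\big[\sH_x(H)+A|\partial_xH|^2\sH_x(V)\big]\\-C_m\sum_e\E\big[s|H|[H]+s^2|H|^2+A\delta^2[H]^2\big].
\end{multline}

\emph{Step 3: absorption.} By \eqref{e:hardy}, $\sum_x\E\sH_x(H)\le C\cF(H)+C_m\cK(H)$. For the weighted term consider $w_x=\partial_xH\otimes(\partial_xV-\la_-\mathbf 1)$, whose second factor has entries in $[0,\delta]$. By the product rule and finite energy, for $z\neq x$,
\begin{equation}\label{e:prod}
\begin{gathered}
\E\big[|\partial_xH|^2|\partial_z\partial_xV|^2\big]\le C\E|\partial_zw_x|^2+C\delta^2\E|\partial_z\partial_xH|^2,\\ \sum_x\cD^x(w_x)\le C\cF_H+C\delta^2\cF(H).
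\end{gathered}
\end{equation}
Applying \eqref{e:hardy} to $w_x$, and using \eqref{e:Q}, we get
\[\sum_x\E\big[|\partial_xH|^2\sH_x(V)\big]\le C\cF_H+C_m\delta^2\big(\cQ(H)+\cK(H)\big).\]
Fix $m$ so large that the factor $cm^{-1/2}$ in \eqref{e:far} absorbs the resulting multiples of $m^{-1}(\cF(H)+A\cF_H)$. Bound the last sum in \eqref{e:near} by Young's inequality and \eqref{e:Q}. With new constants,
\begin{equation}\label{e:final}
\cW(H,-LH)\ge c\cQ(H)+cA\big(\cD_H+\cF_H+\cG(H)\big)-C\cK(H)-CA\delta^2\cQ(H).
\end{equation}
For $A=0$ this is (i).

For (ii), bound $s^2$ in $\cK(H)$ by \eqref{e:norms}. In each resulting term use $|H|\le|\partial_yH|+C[H]$ at a site $y$ of that term, together with $s\le C\delta$. Then use \eqref{e:prod}, \eqref{e:trans} for $w_y$, and \eqref{e:Q}. This gives
\[\cK(H)\le C\big(\cD_H+\cF_H+\cG(H)+\delta^2\cQ(H)\big).\]
If $A=1/\delta$ and $\delta$ is small, both negative terms in \eqref{e:final} are absorbed.
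\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t:poincare}}
Take $A=1/\delta$ and $H_t=e^{tL}H$. Then $\frac d{dt}\cW(H_t,H_t)\le-2c\cQ(H_t)$, so
\[\Var(H_t)=2\int_t^\infty\cD(H_{t'})\,dt'\le C\cW(H_t,H_t).\]
The map $x\mapsto\partial_xH_t$ vanishes outside $U$, and its increment along $e$ is $O([H_t]_e)$. The discrete Poincar\'e inequality, \eqref{e:Q} and \eqref{e:Wequiv} give $\cW(H_t,H_t)\le CN^2\cQ(H_t)$. Conclude by Gronwall's lemma and \eqref{e:Wequiv}. \qed

\section{Proof of Theorem~\ref{t:hydro}}\label{s:hydro}
In \S\S\ref{s:hydro}--\ref{s:fluct} we take $U=\Omega_\eps$ and $A=0$, and constants may depend on the macroscopic data. For $X=X(x,\eta)$ write $\langle X\rangle=\eps^d\sum_{x\in\Omega_\eps}\E X(x,\cdot)$. Convergence in measure and uniform integrability refer to this measure, as $\eps\downarrow0$. Lattice functions are identified with piecewise constant functions of $q=\eps x$.

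For $\psi\in C^1_b(\R^d)$ let $P_\psi=\sum_{x\in\Z^d}\psi(\eps x)\eta_x$. We say that $G$ has \emph{boundary datum} $\psi$ if $G-P_\psi$ is interior, and we then define $LG$ by \eqref{e:gen}. For example, $V$ has boundary datum $\vartheta$. An \emph{ansatz} of range $n$ with boundary datum $\psi$ is a function
\[P=P_\phi+\eps\sum_x\tau_xw(\eps x).\]
Here $\phi\in\psi+C_c^\infty(\Omega)$, and $w(q)$ is a function of $\eta_{B_n}$ which is continuous in $q$ and compactly supported in $\Omega$. Let $\Psi^P(q)=\ell_{\nabla\phi(q)}+\Sigma w(q)$. Uniformly in $\eta$ and in $x$ near $\Omega_\eps$,
\begin{equation}\label{e:ansatz}
\eps^{-1}J_{x+B}P=\tau_x\Psi^P_B(\eps x)+o(1),\qquad\partial_xP=\phi(\eps x)\mathbf 1+o(1).
\end{equation}

\subsection{Entropy estimates}
\begin{lemma}\label{l:entropy}
Let $P$ be an ansatz of range $n$ with boundary datum $\vartheta$, and let $H=V-P$. For each $e$, freeze the complement of a cube $B$ around $e$ whose radius is large enough in terms of $n$. Let $\cN_B=\sum_{x\in B}(1-\sE_{x,\la})$. Then
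\begin{align}
c\cD(H)&\le-\sum_e\E\tilde\Gamma_e(P,H),\label{e:ent1}\\
c\cF(H)&\le C\cD(H)-\sum_e\E\,\sE_{B,\la}\Gamma_e(\cN_BH,P)+C_n\sum_e\E\,\mathsf{err}_e,\label{e:ent2}
\end{align}
where $\mathsf{err}_e=\big(\Gamma_e(V)^{1/2}+[P]\big)\big(s+[P]\big)\big(s+[P]+|H|\big)$. Apart from the indicated dependence on $n$, the constants depend on $P$ only through a bound on $\Lip(P)$.
\end{lemma}
\begin{proof}
By \eqref{e:stat} and \eqref{e:ibp}, $\sum_e\E\tilde\Gamma_e(V,H)=0$. Also $\tilde\Gamma_e(V,H)-\tilde\Gamma_e(P,H)\ge c\Gamma_e(H)$. This gives \eqref{e:ent1}.

Let $p_x^P$ be the law of $\eta_x$ proportional to $\pi(\eta_x)e^P$, the other coordinates being frozen. Let $h_x=\log(p_x/p_x^P)(\eta_x)$, which is zero for $x\notin U$. Then $\sum_x\sum_e\E L_eh_x=0$. Fix $e$. For $x\notin B$, jumps along $e$ do not change $p_x^P$, and therefore
\[\E L_eh_x=-\sum_b\E\big[c_b\Ent(p_x\mid p_x^b)\big]\le-c\,\E\Gamma_e(\partial_xH).\]
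For $x\in B$, write $V=a+\la S_B+v$ and $P=a'+\la'S_B+v'$, with $v=O(s)$ and $v'=O([P])$. Then $\log p_x=\log\pi_\la+(1-\sE_{x,\la})v+O(s^2)$, and similarly for $p_x^P$. Since $|\la-\la'|=O(s+[P]+|H|)$,
\[\nabla_b\sum_{x\in B}h_x=\nabla_b\cN_BH+O\big((s+[P])(s+[P]+|H|)\big).\]
By \eqref{e:ibp} and \eqref{e:freeze},
\[\sum_{x\in B}\E L_eh_x=-\E\,\sE_{B,\la}\Gamma_e(\cN_BH,H+P)+O(\E\,\mathsf{err}_e).\]
In $\sE_{B,\la}\Gamma_e(\cN_BH,H)$, each $x\in B\setminus e$ contributes at least $c\,\sE_{B,\la}\Gamma_e(\partial_xH)$. The two sites of $e$ together contribute at least $-C\sE_{B,\la}[\Gamma_e(H)^{1/2}[H]_e]$. Returning to $\mu$ costs another $O(\E\,\mathsf{err}_e)$. Sum over $e$, and use \eqref{e:Q} and Young's inequality.
\end{proof}

Take $P=P_\vartheta$, so that $[P]=O(\eps)$. Then \eqref{e:ent1} gives $\cD(H)\le C\eps^{2-d}$. Since $s\le[H]+[P]$, the right side of \eqref{e:ent2} is at most $C\eps^{2-d}+C\eps^{1-d/2}\cQ(H)^{1/2}$. With \eqref{e:Q} and \eqref{e:p} we obtain, for all fixed cubes $B$ and $\La\ni0$,
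\begin{equation}\label{e:apriori}
\cQ(V-P_\vartheta)\le C\eps^{2-d},\qquad\big\langle s_{x+B}^2+\Gamma^{x+\La}(p_{x+\La})\big\rangle\le C\eps^2 .
\end{equation}

\subsection{Two-scale limits}
Let $\la_x=u_xV$. It differs by $O(s_B)$ from the frozen value $\la$ of any cube $B\ni x$. By \eqref{e:freeze} and \eqref{e:apriori}, along a subsequence the image of $\langle\cdot\rangle$ under $(\eps x,\la_x,\tau_x\eta)$ converges to a measure of the form $\mathsf m(dq,d\la)\nu_\la(d\eta)$. Averaging over large cubes and using the law of large numbers for $\nu_\la$, we get for continuous $g$
\begin{equation}\label{e:lln}
\E\Big|\eps^d\sum_{x\in\Omega_\eps}\big(g(\eps x,\tau_x\eta)-\sE_{\la_x}g(\eps x,\cdot)\big)\Big|\longrightarrow0 .
\end{equation}

\begin{lemma}\label{l:twoscale}
Let $G$ have boundary datum $\psi$, with $\cQ(G-P_\psi)\le C\eps^{2-d}$. Let $Z$ be interior and uniformly bounded, with $|Z|_{B_R(x)}\to0$ in measure for each $R$. Along a further subsequence there are potentials $\Psi=\Psi^{Z,G}(q,\la)$ at $\la$, with $\int\|\Psi\|^2d\mathsf m<\infty$, such that for all finite $B$ and continuous $g$,
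\[\big\langle Z\,g(\eps x,\la_x,\tau_x\eta)\,\eps^{-1}J_{x+B}G\big\rangle\longrightarrow\int\sE_\la\big[g(q,\la,\cdot)\Psi_B\big]\,d\mathsf m .\]
\end{lemma}
\begin{proof}
By \eqref{e:Q}, $\eps^{-1}ZJ_{x+B}G$ is bounded in mean square. So the corresponding signed measures have limit points with densities $\Psi_B\in L^2(\mathsf m\,\nu_\la)$, and mean squares are lower semicontinuous.

Resetting finitely many coordinates near $x$ changes $\la_x$ and $Z$ by $o(1)$ in measure. It changes $\mu$ by a bounded factor, which by \eqref{e:freeze} is asymptotic to the factor for $\nu_{\la_x}$. Hence such operations commute with the limit. Shifts do too, since $\la_{x+z}-\la_x\to0$ in measure. This gives the consistency and shift relations.

By lower semicontinuity, the first two terms of \eqref{e:potnorm} are $\mathsf m$-integrable. By \eqref{e:trans} for $w=\partial_xG$ and Fatou's lemma, the condition in \eqref{e:eqhardy} holds $\mathsf m$-a.e. So the third term is integrable too.
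\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t:hydro}}
We have $|\la_x-\la_y|\le Cs_e$ for $e=\{x,y\}$, and $\la_z=\vartheta(\eps z)$ outside $\Omega_\eps$. By \eqref{e:apriori} and Rellich's theorem, the random function $x\mapsto\la_x$ converges in law in $L^2(\Omega)$, along a subsequence, to some $\la^*$ with $\E\int|\nabla\la^*|^2<\infty$. The difference $\la^*-\vartheta$, extended by zero, lies in $H^1(\R^d)$. As $\Omega$ is Lipschitz, $\la^*\in\vartheta+H_0^1(\Omega)$.

Fix $\varphi\in C_c^\infty(\Omega)$. Let $Z$ be either $1$ or $Z_\varphi=\eps^d\sum_x\varphi(\eps x)(\eta_x-\rho(\bl(\eps x)))$, and let $\Psi=\Psi^{Z,V}$. Apply \eqref{e:stat} and \eqref{e:ibp} to $Zh$, where $h=\eps\sum_x\varphi_1(\eps x)\tau_xw$, $\varphi_1\in C_c^\infty(\Omega)$ and $w$ is local. Since $h\nabla_bZ=O(\eps^2)$, multiplying by $\eps^{d-2}$ and passing to the limit gives
\[\int\varphi_1\,\cE_\la(\Psi,\Sigma w)\,d\mathsf m=0 .\]
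Replace $w$ by $w_l=w\,\theta(S_{B_l}/|B_l|)$ with $\theta$ smooth. A jump changes $O(l^{d-1})$ translates of $S_{B_l}/|B_l|$, each by $O(l^{-d})$. Hence $\nabla_b\Sigma w_l\to\theta(\rho(\la))\nabla_b\Sigma w$ in $L^2(\nu_\la)$, boundedly, as $l\to\infty$. Since $\varphi_1$ and $\theta$ are arbitrary, $\cE_\la(\Psi,\Sigma w)=0$ for $\mathsf m$-a.e.\ $(q,\la)$. By Proposition~\ref{p:corr}(ii), $\Psi=\Psi_{\la,a}$, where $a=a(q,\la)$ is the slope of $\Psi$.

Now let $Z=Z_\varphi$, and apply \eqref{e:stat} and \eqref{e:ibp} to $\eps^{-2}Z^2$. In the limit, by Proposition~\ref{p:corr}(i) and the definition of the slope,
\[0=\int\sigma(\la)\,a\cdot\nabla\varphi\,d\mathsf m=\lim_{\eps\downarrow0}\sum_i\Big\langle Z\,\frac{\partial\varphi}{\partial q_i}\,\sigma(\la_x)\frac{\la_{x+\mathsf e_i}-\la_x}\eps\Big\rangle=-\lim_{\eps\downarrow0}\big\langle Z\,\Phi(\la_x)\Delta\varphi\big\rangle .\]
By \eqref{e:lln} and the harmonicity of $\Phi(\bl)$, this says
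\[\E\Big[\int_\Omega\varphi\,\big(\rho(\la^*)-\rho(\bl)\big)\ \int_\Omega\nabla\varphi\cdot\nabla\big(\Phi(\la^*)-\Phi(\bl)\big)\Big]=0 .\]
The identity extends to $\varphi\in H^1_0(\Omega)$. Apply it to an orthonormal basis of Dirichlet eigenfunctions, divide by the eigenvalues, and sum. We get
\[\E\int_\Omega\big(\rho(\la^*)-\rho(\bl)\big)\big(\Phi(\la^*)-\Phi(\bl)\big)=0 .\]
Both $\rho$ and $\Phi$ are strictly increasing, so $\la^*=\bl$. Thus $\la_x-\bl(\eps x)\to0$ in measure, and \eqref{e:lln} proves the theorem. \qed

\medskip
From now on two-scale limits are functions of $q$ alone. The case $Z=1$ above gives
\begin{equation}\label{e:PsiV}
\Psi^{1,V}=\Psi_{\bl,\nabla\bl}.
\end{equation}

\subsection{The first correction to local equilibrium}\label{s:strong}
Let $\phi\in\psi+H_0^1(\Omega)$ be bounded. Choose uniformly bounded $\phi_k\in\psi+C_c^\infty(\Omega)$ converging to $\phi$ in $H^1(\Omega)$, and cutoffs $\theta_k\in C_c(\Omega;[0,1])$ increasing to $1$. The ansatz $P$ \emph{adapted to $\phi$} is built from $\phi_k$ and $w=\theta_kw^n_{\bl,\nabla\phi_k}$. Write
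\[\Lim=\limsup_{n\to\infty}\ \limsup_{k\to\infty}\ \limsup_{\eps\downarrow0}.\]
By \eqref{e:ansatz}, Proposition~\ref{p:corr}(i) and dominated convergence,
\begin{equation}\label{e:adapted}
\eps^{-1}[P]_{x+B}\le C_{n,B}|\nabla\phi_k(\eps x)|+o(1),\qquad\Lim\int_\Omega\|\Psi^P-\Psi_{\bl,\nabla\phi}\|^2=0 .
\end{equation}

\begin{lemma}\label{l:pair}
Suppose that $\Psi^{1,G}=\Psi_{\bl,\nabla\phi}$, that $P$ is adapted to $\phi$, and that $H=G-P$. Let $\cM_B$ be either $\cN_B$ or $\sum_{\La\subset B}\omega_\La(1-\sE_{\La,\la})$, where $B$ is a large cube around $e$ whose radius may depend on $n$. Then, for continuous $g$,
\[\Lim\ \eps^{d-2}\Big|\sum_e\E\big[g(\la)\,\sE_{B,\la}\Gamma_e(\cM_BH,P)\big]\Big|=0 .\]
\end{lemma}
\begin{proof}
The summand is linear in $H$ and vanishes for affine $H$. By Lemma~\ref{l:twoscale} and \eqref{e:ansatz}, the normalized sum converges as $\eps\downarrow0$ to $\int g(\bl)\sum_i\sE_\bl\Gamma_{e_i}(\cM_B\Psi,\Psi^P)$, where $\Psi=\Psi_{\bl,\nabla\phi}-\Psi^P$. The cubes meeting $e_i$ together contribute at most $C\|\Psi\|\|\Psi^P\|$ to the integrand. For the other cubes, the projection $1-\sE_{\La,\bl}$ commutes with jumps along $e_i$ and can be put on both arguments. By the Cauchy--Schwarz and Efron--Stein inequalities they also contribute at most $C\|\Psi\|\|\Psi^P\|$, with $C$ independent of $B$. Conclude by \eqref{e:adapted}.
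\end{proof}

\begin{proposition}\label{p:strong}
If $P$ is adapted to $\bl$, then $\Lim\eps^{d-2}\cQ(V-P)=0$. In particular, $\eps^{-2}s^2_{x+B}$ and $\eps^{-2}\Gamma^{x+\La}(p_{x+\La})$ are uniformly integrable.
\end{proposition}
\begin{proof}
Let $H=V-P$. By \eqref{e:PsiV}, $\eps^{d-2}$ times the right side of \eqref{e:ent1} converges to $-\int\cE_\bl(\Psi^P,\Psi_{\bl,\nabla\bl}-\Psi^P)$. Hence $\Lim\eps^{d-2}\cD(H)=0$. In particular, $\eps^{-2}\Gamma_e(V)$ is uniformly integrable.

In \eqref{e:ent2}, the second term on the right is handled by Lemma~\ref{l:pair}. For the last term, fix $n$ and consider the three factors of $\mathsf{err}_e$. By \eqref{e:adapted}, the first factor divided by $\eps$ has a uniformly integrable square, uniformly in $k$. The second divided by $\eps$ is bounded in mean square. The third is bounded, and is at most $C|\bl-\phi_k|+o(1)$ in measure. So $\eps^{d-2}\sum_e\E\,\mathsf{err}_e$ vanishes as $\eps\downarrow0$ and then $k\to\infty$.

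Uniform integrability follows from \eqref{e:Q} and \eqref{e:p}, since the corresponding quantities for $P$ are bounded for fixed $n$ and $k$.
\end{proof}

\section{Proofs of Theorems~\ref{t:current}, \ref{t:dyn}, and~\ref{t:stat}}\label{s:fluct}
\subsection{The linearized equation}
We write $uG\to\phi$ if the random function $x\mapsto u_xG$ converges to the deterministic function $\phi$ in $L^2(\Omega)$, in probability.

\begin{proposition}\label{p:lin}
Let $G$ have boundary datum $\psi$, with $\Lip(G)+\Lip(\cL G)\le C$. Then $\cQ(G-P_\psi)\le C\eps^{2-d}$, and the following hold.
\begin{enumerate}
\item[(i)] If $uG\to\phi$, then $\phi\in\psi+H_0^1(\Omega)$ and $\eps^{d-2}\sum_e\Gamma_e(G)\to\int_\Omega\sigma(\bl)|\nabla\phi|^2$ in $L^1(\mu)$.
\item[(ii)] Let $\alpha\ge0$ and $f\in C(\overline\Omega)$. If $\alpha G-\cL G-F_f$ does not depend on $\eta_{\Omega_\eps}$, then $uG\to\phi$, where $\phi\in\psi+H_0^1(\Omega)$ solves $\alpha\phi-\sD(\bl)\Delta\phi=f$.
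\end{enumerate}
\end{proposition}
\begin{proof}
We pass to subsequences freely, since all limits will be identified.

\emph{Step 1: the a priori bound.} Let $P$ be an ansatz with boundary datum $\psi$, and let $H=G-P$. The function $L_eP$ is local, so only boundedly many cubes contribute to $\cW(H,\Pi L_eP)$. Freezing as in \eqref{e:near1},
\[\cW(H,-LP)=\sum_e\E\Big[\chi(\la)^{-1}\sE_{B,\la}\Gamma_e(\cM_BH,P)+O_n\big(s|H|[P]\big)\Big],\qquad\cM_B=\sum_{\La\subset B}\omega_\La(1-\sE_{\La,\la}).\]
By Proposition~\ref{p:energy}(i) and the bound on $\Lip(\cL G)$,
\begin{equation}\label{e:stab}
c\cQ(H)\le C\eps^2\sum_x\E|\partial_xH|+|\cW(H,LP)|+C\cK(H).
\end{equation}
Take $P=P_\psi$. By \eqref{e:apriori} and \eqref{e:Q}, the right side is at most $C\eps^{2-d}+C\eps^{1-d/2}\cQ(H)^{1/2}$. This proves the bound.

\emph{Step 2: two-scale limits.} Let $L^*$ be the adjoint of $L$ in $L^2(\mu)$, which generates the time-reversed chain, and let $\cL^*=\eps^{-2}L^*$. Let $Z$ be interior, with $Z$ and $\cL^*Z$ uniformly bounded. Then $\cD(Z)\le C\eps^2$. Inequality \eqref{e:trans}, with $x\notin\Omega_\eps$ and $R\asymp\eps^{-1}$, gives for each fixed $B$
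\begin{equation}\label{e:Z}
\langle|Z|^2_{x+B}\rangle=o(\eps^2).
\end{equation}
Let $\bar Z=\lim\E Z$, and let $\phi^Z$ be the weak limit of $x\mapsto\E[Zu_xG]$. By Step 1 and \eqref{e:Q}, $\phi^Z\in\bar Z\psi+H_0^1(\Omega)$, and $\nabla\phi^Z$ is the slope of $\Psi^{Z,G}$.

Let $w$ be a function of $\eta_{B_n}$. For $\La=B_n(x)\subset\Omega_\eps$, let $k_x(G)$ be the covariance of $G$ and $\tau_xw$ under $\sE_{\La,\bl(\eps x)}$. Edges disjoint from $\La$ commute with $k_x$, so
\[Lk_x(G)-k_x(LG)=\sum_{e\cap\La\ne\emptyset}\big(L_ek_x(G)-k_x(L_eG)\big).\]
Multiply by $Z$ and take expectations. The left side becomes $O(\eps^2)$, by the bounds on $\cL^*Z$ and $\Lip(\cL G)$. The right side is a local linear function of $G$ which annihilates affine functions. Divide by $\eps$, average against a test function of $\eps x$, and use Lemma~\ref{l:twoscale}. Since $\sE_\la L_e=0$, the limit is $\cE_\bl(\Psi^{Z,G},\Sigma w)=0$ a.e. By Proposition~\ref{p:corr}(ii),
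\begin{equation}\label{e:PsiG}
\Psi^{Z,G}=\Psi_{\bl,\nabla\phi^Z}.
\end{equation}

\emph{Step 3: proof of \textup{(i)}.} Take $Z=1$, so that $\phi^Z=\phi$. Use \eqref{e:stab} with $P$ adapted to $\phi$. Then $|H|_{x+B}$ is bounded, and is at most $C|\phi-\phi_k|+o(1)$ in measure. After multiplication by $\eps^{d-2}$, each term on the right has $\Lim$ equal to zero. For the first term this is clear. For $\cK(H)$ it follows from the uniform integrability in Proposition~\ref{p:strong}. For $\cW(H,LP)$, apply Lemma~\ref{l:pair} to the main part; by \eqref{e:apriori} and \eqref{e:adapted}, the error is asymptotically at most $C_n\|(\phi-\phi_k)\nabla\phi_k\|_{L^2}$, which vanishes as $k\to\infty$.

Thus $\Lim\eps^{d-2}\cD(G-P)=0$. By Theorem~\ref{t:hydro} and \eqref{e:ansatz}, $\eps^{d-2}\sum_e\Gamma_e(P)\to\int\cE_\bl(\Psi^P)$ in $L^1(\mu)$. Now (i) follows from \eqref{e:adapted}.

\emph{Step 4: the drift.} Let $Z$ be as in Step 2, let $\varphi\in C_c^\infty(\Omega)$, and write $\sR_x=\sR_{p_x}$. We claim that
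\begin{equation}\label{e:drift}
\big\langle\varphi\,\big(Z\,\sR_x(\cL G)-u_xG\,\cL^*Z\big)\big\rangle\longrightarrow-\int_\Omega\nabla\big(\varphi\sD(\bl)\big)\cdot\nabla\phi^Z .
\end{equation}
Write $\sR_xG=\beta\cdot\partial_xG$, where $\beta=\beta(p_x)$ is smooth and has entries summing to $1$. Let $u=u_xG$ and $g=\partial_xG-u\mathbf 1$. Then $g$ is bounded and $\langle|g|^2\rangle=O(\eps^2)$. Since edges not containing $x$ commute with $\partial_x$,
\[\sR_x(LG)=Lu+\beta\cdot Lg+\sum_{e\ni x}\big(\sR_x(L_eG)-L_eu-\beta\cdot L_eg\big).\]
Let $Z^x$ and $Z^e$ be $Z$ with the coordinates at $x$, respectively in $e$, set to zero. Write $\simeq$ for equality up to errors whose absolute values average to $o(\eps^2)$ over the support of $\varphi$. Then
\begin{multline*}
\E[Z\beta\cdot Lg]=\E[g\cdot L^*(Z\beta)]\simeq\E[Zg\cdot L^*\beta]\simeq\E[Z^xg\cdot L^*\beta]=\E[\beta\cdot L(Z^xg)]\\
\simeq\sum_{e\ni x}\E\big[Z^e\big(\beta\cdot L_eg-L_e(\sA_{p_x}G-u)\big)\big].
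\end{multline*}
We justify the three approximations, using the uniform integrability of $\eps^{-2}\gamma_x$, where $\gamma_x=s^2_{B_1(x)}+\Gamma^x(p_x)$.
\begin{itemize}
\item In the first, the product rule leaves $O(\eps^2|g|)$ and a term bounded by $C\cD(Z)^{1/2}\E[\gamma_x|g|^2]^{1/2}$.
\item In the second, $Z$ is replaced by its conditional expectation given $\eta_{\{x\}^c}$, and from here on $Z^x$ denotes this conditional expectation. Changing $\eta_x$ multiplies the reversed rate of a jump $b\not\ni x$ by $1+O(|\nabla_bp_x|)$. So the oscillation of $L^*\beta$ in $\eta_x$ is $O(s_{B_1(x)}+\gamma_x)$. The error is at most $C\E[|\partial_xZ||g|(s_{B_1(x)}+\gamma_x)]$, which is negligible by \eqref{e:Z}.
\item The third is Lemma~\ref{l:ito} with $\Theta=\beta(p)\cdot h$ and $h=Z^xg$. The remainders sum to $O(\E[\gamma_x|g|])$. Replacing $Z^x$ by $Z^e$ costs $O(\E[|Z|_e[G]_e])$ plus $O(\E[s_e|Z|_e[G]_e])$, again negligible by \eqref{e:Z}.
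\end{itemize}
Replacing $Z$ by $Z^e$ also in the remaining local terms, we arrive at
\[\E[Z\sR_x(LG)]\simeq\E[uL^*Z]+\sum_{e\ni x}\E[Z^e\Upsilon_{x,e}],\qquad\Upsilon_{x,e}=\E\big[\xi_{p_x}L_eG-L_e\sA_{p_x}G\mid\eta_{e^c}\big].\]

Freeze $e^c$, where $e=\{x,y\}$, and write $V=a+\la S_e+v$ with $\sE_{e,\la}v=0$ and $v=O(s_e)$. The quantity $\Upsilon_{x,e}$ is smooth in $v$, is linear in $G$, and vanishes for affine $G$. To first order in $v$, the mean and the variance of $p_x$ change by $\sE_{x,\la}[v\bar\eta_x]$ and $\sE_{x,\la}[v(\bar\eta_x^2-\chi)]$. By \eqref{e:adj}, the density of the signed measure $\xi_{p_x}\mu(\cdot\mid\eta_{e^c})$ with respect to $\nu_\la$ is therefore $\bar\eta_x/\chi+\sA_x^*v+O(s_e^2)$. Using \eqref{e:ibp} for the second term of $\Upsilon_{x,e}$,
\[\Upsilon_{x,e}=\sE_{e,\la}\big[-\chi^{-1}\Gamma_e(\eta_x,G)-\Gamma_e(\sA_x^*v,G)+\Gamma_e(v,\sA_xG)\big]+O\big(s_e^2[G]_e\big).\]
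It follows that
\[\varphi(\eps x)\Upsilon_{x,e}+\varphi(\eps y)\Upsilon_{y,e}=\sE_{e,\la}\big[-\chi^{-1}\Gamma_e(P_\varphi,G)+\varphi(\eps x)\cB_e(V,G)\big]+O\big((\eps s_e+s_e^2)[G]_e\big).\]
The error is negligible. By Proposition~\ref{p:strong}, we may replace $V$ in $\cB_e$ by an ansatz adapted to $\bl$, and then pass to the limit by Lemma~\ref{l:twoscale}. By \eqref{e:PsiG} and Proposition~\ref{p:corr}, the left side of \eqref{e:drift} tends to
\[-\int_\Omega\sD(\bl)\nabla\varphi\cdot\nabla\phi^Z-\int_\Omega\varphi\,\sD'(\bl)\nabla\bl\cdot\nabla\phi^Z .\]
The null set in Proposition~\ref{p:corr}(iii) does not matter, since $\nabla\bl=0$ a.e.\ on its preimage. This proves \eqref{e:drift}.

\emph{Step 5: proof of \textup{(ii)}.} Let $v\in H_0^1(\Omega)$ be an eigenfunction, $-\sD(\bl)\Delta v=\gamma v$ with $\gamma>0$. Set
\[Z_0=\int_\Omega(uG-\phi)\frac v{\sD(\bl)},\qquad Z=(\alpha+\gamma-\cL^*)^{-1}Z_0 .\]
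Then $Z$ and $\cL^*Z$ are uniformly bounded, and $\E Z_0=(\alpha+\gamma)\E Z$. Let $\phi^0$ be the weak limit of $x\mapsto\E[Z_0u_xG]$. We have $\sR_x(\cL G)=\alpha\sR_xG-f(\eps x)$, and $\sR_xG-u_xG\to0$ in measure. So \eqref{e:drift} reads
\[\int_\Omega\varphi\,(\phi^0-\gamma\phi^Z-\bar Zf)+\int_\Omega\nabla\big(\varphi\sD(\bl)\big)\cdot\nabla\phi^Z=0 .\]
This extends to compactly supported Lipschitz $\varphi$. As $\sD(\bl)$ is positive and locally Lipschitz, $\varphi\sD(\bl)$ may be any element of $C_c^\infty(\Omega)$, and then of $H_0^1(\Omega)$. Take $\varphi\sD(\bl)=v$ and subtract $\bar Z$ times the weak equation for $\phi$. Since $\phi^Z-\bar Z\phi\in H_0^1(\Omega)$, the eigenvalue equation makes the terms with $\phi^Z$ cancel. What remains is
\[0=\int_\Omega\big(\phi^0-(\alpha+\gamma)\bar Z\phi\big)\frac v{\sD(\bl)}=\lim_{\eps\downarrow0}\E Z_0^2 .\]
By Step 1 and Rellich's theorem, $uG$ is tight in $L^2(\Omega)$. The eigenfunctions are complete, so every limit point equals $\phi$.
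\end{proof}

\subsection{Proof of Theorem~\ref{t:current}}
The jumps of $Q_t(\psi)+F_\psi(\eta(t))$ are the increments $\nabla_bP_\psi$. By stationarity and \eqref{e:ibp},
\[\E Q_t(\psi)=-t\eps^{-2}\sum_e\E\tilde\Gamma_e(V,P_\psi).\]
The formula for the mean follows from \eqref{e:PsiV} and Proposition~\ref{p:corr}(i).

By irreducibility there is $G$ with boundary datum $\psi$ such that $LG$ is constant. Let $G^\circ$ be $G$ with the exterior coordinates set to zero. Then $Q_t(\psi)+G^\circ(\eta(t))-t\cL G$ is a martingale with jumps $\nabla_bG$. Hence
\[\lim_{t\to\infty}t^{-1}\Var Q_t(\psi)=2\eps^{-2}\sum_e\E\Gamma_e(G).\]
Also, $G^\circ(\eta+\delta_x)-G^\circ(\eta)$ is the limit, as $t\to\infty$, of the difference between the means of $Q_t(\psi)$ started from $\eta+\delta_x$ and from $\eta$. Under the coupling of Lemma~\ref{l:mono}, the two currents agree until the extra particle disappears at some reservoir $z$. Afterwards they differ by $\psi(\eps z)$. Thus $\Lip(G)\le\|\psi\|_\infty$. Proposition~\ref{p:lin} with $\alpha=0$ and $f=0$ gives the formula for the variance.

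In the case of two reservoirs, $\Phi(\bl)=\Phi(\la_0)+(\Phi(\la_1)-\Phi(\la_0))\hat\psi$. For continuous $g$, testing $\Delta\hat\psi=0$ against $\int_0^{\hat\psi}g-\hat\psi\int_0^1g$ gives $\int g(\hat\psi)|\nabla\hat\psi|^2=\mathrm{Cap}\int_0^1g$, where $\mathrm{Cap}=\int|\nabla\hat\psi|^2$. The two limits are therefore $\mathrm{Cap}\int_{\la_1}^{\la_0}\sigma$ and $2\,\mathrm{Cap}\int_{\la_1}^{\la_0}\sigma^2\big/\int_{\la_1}^{\la_0}\sigma$. This proves \eqref{e:fano}. \qed

\subsection{Proof of Theorem~\ref{t:dyn}}
For $h\in L^1(0,\infty)$ let $G=\int_0^\infty h(t)e^{t\cL}F_f\,dt$. By Lemma~\ref{l:mono}, $\Lip(G)\le\|h\|_1\|f\|_\infty$. We claim that $uG\to\int_0^\infty h(t)\sT_tf\,dt$. For $h(t)=e^{-\alpha t}$ this is Proposition~\ref{p:lin}(ii). The general case follows because these functions span a dense subspace of $L^1$.

Now set
\[G_s=\sum_j\int_0^\infty h_j(s+t)\,e^{t\cL}F_{f_j}\,dt .\]
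Then $uG_s\to\phi_s$, $G_s=0$ for large $s$, and $(\frac{d}{ds}+\cL)G_s=-\sum_jh_j(s)F_{f_j}$. In particular, $\Lip(G_s)$ and $\Lip(\cL G_s)$ are bounded uniformly in $s$ and $\eps$. The martingale
\[M_t=\eps^{d/2}\Big(G_t(\eta(t))-G_0(\eta(0))+\sum_j\int_0^th_j(s)F_{f_j}(\eta(s))\,ds\Big)\]
has the random variable of the theorem as its terminal value. Its jumps are $O(\eps^{d/2})$, and its predictable quadratic variation is
\[2\int_0^t\eps^{d-2}\,\Pi\sum_e\Gamma_e(G_s)(\eta(s))\,ds .\]
By stationarity, Proposition~\ref{p:lin}(i) and dominated convergence, this tends in $L^1$ to $2\int_0^t\int_\Omega\sigma(\bl)|\nabla\phi_s|^2$. Martingales started at zero, with uniformly vanishing jumps and with predictable quadratic variations converging in probability to a deterministic continuous function, converge to a Gaussian martingale with that variance \cite[Thm.~7.1.4]{EK}. \qed

\subsection{Proof of Theorem~\ref{t:stat}}
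Write $\|H\|_\eps^2=\eps^d\Var H$. By Theorem~\ref{t:poincare},
\begin{equation}\label{e:forget}
\E\big|Y_t(f)-\tilde Y_t(f)\big|^2=\|e^{t\cL}F_f\|_\eps^2\le Ce^{-ct}\|f\|_\infty^2 .
\end{equation}
We also need continuity in time. Let $\alpha=1/t$ and $G=(\alpha-\cL)^{-1}F_f$. Since $\cL G=\alpha G-F_f$, we have $\|F_f-e^{t\cL}F_f\|_\eps\le3\|F_f-\alpha G\|_\eps$. By the Poincar\'e inequality and Proposition~\ref{p:lin},
\[\limsup_{\eps\downarrow0}\|F_f-\alpha G\|_\eps\le C\big\|f-\alpha(\alpha-\sD(\bl)\Delta)^{-1}f\big\|_{L^2(\Omega)},\]
and the right side vanishes as $\alpha\to\infty$. Since $\E|Y_t(f)-Y_0(f)|^2\le2\|F_f\|_\eps\|F_f-e^{t\cL}F_f\|_\eps$,
\begin{equation}\label{e:cont}
\lim_{t\downarrow0}\limsup_{\eps\downarrow0}\E|Y_t(f)-Y_0(f)|^2=0 .
\end{equation}

By stationarity, $\sum_jY_{t_j}(f_j)$ has the law of $\sum_jY_{T+t_j}(f_j)$. Let $h_j$ be a smooth probability density concentrated near $T+t_j$. By \eqref{e:forget} and \eqref{e:cont}, this sum is close in $L^2$ to $\sum_j\int h_j(t)\tilde Y_t(f_j)\,dt$, asymptotically in $\eps$, when $T$ is large and the $h_j$ are concentrated. Theorem~\ref{t:dyn} applies to the latter variable.

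The map $t\mapsto\mathbf 1_{t>0}\sT_tf_j$ lies in $L^2(\R;H_0^1(\Omega))$. So, as the $h_j$ concentrate and $T\to\infty$, the limiting variance tends to
\[2\int_{\R}\int_\Omega\sigma(\bl)\Big|\sum_j\mathbf 1_{s<t_j}\nabla\sT_{t_j-s}f_j\Big|^2dq\,ds .\]
This is the variance given by \eqref{e:cov}. The Cram\'er--Wold device completes the proof. \qed

\section{Appendix}\label{s:app}
\subsection{Moving a particle under a measure of finite energy}\label{s:moving}
We prove \eqref{e:trans}. The usual path argument shifts all occupation numbers along a path, which may change $\mu$ by an unbounded factor. We use paths which change only a bounded number of coordinates at any time.

\begin{lemma}\label{l:moving}
Let $\gamma$ be a self-avoiding path of $n$ edges from $z$ to $z'$. For interior $w$,
\[\E\Big[\mathbf 1\{\eta_z,\eta_{z'}<K\}\,|w(\eta+\delta_z)-w(\eta+\delta_{z'})|^2\Big]\le Cn\log^C(3n)\sum_{e\in\gamma}\E\Gamma_e(w).\]
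\end{lemma}
\begin{proof}
We first describe a \emph{relay}. Let $y_0,\dots,y_k$ be distinct sites. Each is marked either as a receiver, which must not be full in $\eta$, or as a donor, which must not be empty; $y_0$ and $y_k$ are receivers. For consecutive receivers $y_i,y_j$, pass from $\eta+\delta_{y_i}$ to $\eta+\delta_{y_j}$ by the transfers
\[y_{j-1}\to y_j,\quad y_{j-2}\to y_{j-1},\quad\dots,\quad y_i\to y_{i+1}.\]
The intermediate configurations are $\eta+\delta_{y_i}+\delta_{y_j}-\delta_{y_{j'}}$ with $i\le j'\le j$. Altogether this leads from $\eta+\delta_{y_0}$ to $\eta+\delta_{y_k}$, and uses each transfer once.

Let $l=\lceil\log 3n\rceil$. Cut the inner sites of $\gamma$ into consecutive blocks of between $l$ and $2l$ sites; if there are fewer than $l$ inner sites, use no blocks. Mark the blocks independently. A block with $N_1$ particles and $N_0$ vacancies is a receiver with probability $1/(1+e^{N_1-N_0})$, and a donor otherwise. With probability at least $1/2$, no receiver block is full and no donor block is empty.

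On this event choose the first admissible site in each block, and run the relay through $z$, these sites, and $z'$. Carry out each transfer by a second relay along $\gamma$, in which the full intermediate sites are the donors. We obtain a sequence of nearest-neighbor jumps from $\eta+\delta_z$ to $\eta+\delta_{z'}$ which uses each edge of $\gamma$ once.

Let $\zeta$ be the configuration when the edge $e$ is used. It differs from $\eta$ at a bounded number of sites. These lie at $z$ or $z'$, within $4l$ steps of $e$, or in one of a bounded number of receiver blocks nearest to $e$ on either side. Thus, given $\zeta$, $e$ and the marks, there are at most $Cl^C$ possibilities for $\eta$. For each of them,
\[\mu(\eta)\,\mathbb P(\text{marks}\mid\eta)\le C\mu(\zeta)\,\mathbb P(\text{marks}\mid\zeta),\]
where $\mu$ is restricted to $U\cup\gamma$. Apply the Cauchy--Schwarz inequality to the $n$ increments, change variables from $\eta$ to $\zeta$, and sum over the marks.
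\end{proof}

By Lemma~\ref{l:moving} and finite energy,
\[\E|\partial_zw|^2\le C_0\,\E|\partial_{z'}w|^2+Cn\log^C(3n)\sum_{e\in\gamma}\E\Gamma_e(w).\]
Indeed, let $\eta_z<K$. If $\eta_{z'}<K$, pass from $\eta$ to $\eta+\delta_z$ through $\eta+\delta_{z'}$. If $\eta_{z'}=K$, pass through $\eta-\delta_{z'}+\delta_z$.

Let $a_R$ be the average of $\E|\partial_zw|^2$ over $B_R(x)\setminus\{x\}$. Average the last inequality over $z$ in this set and $z'\in B_{MR}(x)\setminus\{x\}$. Use paths which correct one coordinate at a time, with a bounded detour around $x$ and loops erased. They have length at most $C_MR$, and each edge lies on at most $C_MR^{d+1}$ of them. Since $d\ge3$,
\[a_R\le C_0a_{MR}+C_MR^{2-d}\log^C(3R)\,\cD^x(w)\le C_0a_{MR}+C'_MR^{-1/2}\cD^x(w).\]
Choose an integer $M\ge4C_0^2$ and iterate. As $w$ is interior, $a_{M^jR}=O(M^{-jd})$, so the remainder vanishes. This proves \eqref{e:trans}. \qed

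\subsection{Proof of Proposition~\ref{p:corr}}\label{s:corrproof}
First note that a potential with $\cE_\la(\Psi)=0$ is zero. Indeed, all $\nabla_b\Psi$ vanish, so the second term of \eqref{e:potnorm} is zero. The third term is finite, so the condition in \eqref{e:eqhardy} holds, and the third term is zero too.

Fix a Euclidean unit vector $a$. Write $\Psi^n=\Psi^n_{\la,a}$ and $\sigma_n=\cE_\la(\Psi^n)$, so that $\sigma_n\downarrow\sigma$. Let $T$ be a single-site operator with $T1=0$ and $T\eta=t\eta+\mathrm{const}$. Then $\sum_zT_z$ maps $\Sigma w$ to $\Sigma(\sum_zT_zw)$, without enlarging the support of $w$. It maps $\ell_a$ to $t\ell_a$, up to a constant. The Euler--Lagrange equation for $\Psi^n$ therefore gives
\begin{equation}\label{e:ward}
\cE_\la\Big(\Psi^n,\sum_zT_z\Psi^k\Big)=t\sigma_n,\qquad k\le n .
\end{equation}

(i) Take $T_z=1-\sE_{z,\la}$. In \eqref{e:ward}, the sites $z$ outside the edge contribute the symmetric form
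\[\mathsf F(\Psi^n,\Psi^k)=\sum_{e\not\ni0}\sE_\la\Gamma_e(T_0\Psi^n,T_0\Psi^k).\]
On the diagonal it is comparable to the second term of \eqref{e:potnorm}. The two sites of the edge contribute a form $\mathsf L$ with $|\mathsf L(\Psi,\Psi')|\le C\cE_\la(\Psi)^{1/2}\|\Psi'\|$. Thus
\[\mathsf F(\Psi^n,\Psi^k)=\sigma_n-\mathsf L(\Psi^n,\Psi^k).\]
For $k=n$, this and \eqref{e:eqhardy} give $\|\Psi^n\|^2\le C+C\|\Psi^n\|$, which is the uniform bound.

Since $\cE_\la(\Psi^n-\Psi^k)=\sigma_k-\sigma_n$, the increments $\nabla_b\Psi^n$ converge strongly. By the first paragraph, $\Psi^n$ then has a unique weak limit point. Hence $\mathsf L(\Psi^n,\Psi^k)$ converges as $n\ge k\to\infty$, and so does $\mathsf F(\Psi^n,\Psi^k)$. This makes $\Psi^n$ Cauchy for $\mathsf F$, and by \eqref{e:eqhardy} Cauchy in norm. The Euler--Lagrange equations pass to the limit and give the stated identity.

(ii) Subtracting $\Psi_{\la,a}$, we may assume that the slope is zero. Let $w_n=|B_n|^{-1}\sE_\la[\Psi_{B_n}\mid\eta_{B_n}]$. For $b=(x,y)$,
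\[\nabla_b\Sigma w_n=|B_n|^{-1}\sum_\La\nabla_b\sE_\la[\Psi_\La\mid\eta_\La],\]
where $\La$ runs over the translates of $B_n$. Cubes containing both $x$ and $y$ give $\sE_\la[\nabla_b\Psi\mid\eta_\La]$, and their total contribution converges to $\nabla_b\Psi$ in $L^2$.

There are $(2n+1)^{d-1}$ cubes containing only $y$, and each gives an entry of $\sE_\la[\partial_y\Psi_\La\mid\eta_\La]$. Equally many contain only $x$, and each gives minus an entry of $\sE_\la[\partial_x\Psi_\La\mid\eta_\La]$. By the Efron--Stein inequality and \eqref{e:potnorm}, these entries have variance at most
\[C\sum_{0<|z|\le2n}\sE_\la|\partial_z\partial_0\Psi|^2=o(n^2).\]
Their means are $\sE_\la u_{x'}\Psi_\La+O(1)$, where $x'$ is the endpoint lying in $\La$. The number $\sE_\la u_{x'}\Psi_\La$ does not depend on $x'\in\La$, because the slope is zero. It does not depend on $\La$, by the shift relation. So it cancels between the two families, whose total contribution is $o(1)$ in $L^2$.

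Thus $\cE_\la(\Psi)=\lim_n\cE_\la(\Psi,\Sigma w_n)=0$, and $\Psi=0$.

(iii) Let $\Psi=\ell_a+\Sigma w$. By shift invariance, $a_i=\chi^{-1}\sE_\la[(\eta_{\mathsf e_i}-\eta_0)\Psi]$. This functional annihilates functions which are invariant under jumps along $e_i$, so $|a_i|^2\le C\cE_\la(\Psi)$. Hence $\sigma\ge c>0$ on $I_0$.

Now take $T=\bar\eta+\chi(\sA-\sA^*)$, where $\bar\eta$ acts by multiplication. We have $\sA1=0$ and $\sA\bar\eta=1$. By \eqref{e:adj} and $\chi'=\sE_\la\bar\eta^3$, we get $T1=0$ and $T\bar\eta=2\chi+(\chi'/\chi)\bar\eta$.

For $z\notin e$, the antisymmetric part of $T_z$ commutes with jumps along $e$ and drops out. Thus $\sE_\la\Gamma_e(\Psi^n,T_z\Psi^n)=\sE_\la[\bar\eta_z\Gamma_e(\Psi^n)]$. Since $S_e$ is conserved along $e$,
\[\sum_{z\in e}\sE_\la\Gamma_e(\Psi^n,T_z\Psi^n)=\sum_{z\in e}\sE_\la[\bar\eta_z\Gamma_e(\Psi^n)]+\chi\,\sE_\la\cB_e(\Psi^n,\Psi^n).\]
As $\Psi^n$ is a minimizer over a space which does not depend on $\la$, we have $\sigma_n'=\sum_i\sum_z\sE_\la[\bar\eta_z\Gamma_{e_i}(\Psi^n)]$. So \eqref{e:ward} with $k=n$ becomes
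\[\Big(\frac{\sigma_n}\chi\Big)'=-\sum_i\sE_\la\cB_{e_i}(\Psi^n,\Psi^n).\]
By (i), the right side is bounded on $I_0$ and converges for each $\la$. Integrating in $\la$ and letting $n\to\infty$ shows that $\sD$ is locally Lipschitz, with the stated derivative for $a'=a$. The bilinear form in $(a,a')$ is invariant under the symmetries of the cube, so it is a multiple of $a\cdot a'$. \qed

\end{document}
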